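# Finite-time blow-up for higher-order heat equations with absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $m\ge3$ we prove that $u_t+(-\Delta)^mu+|u|^{p-1}u=0$ has solutions that blow up in finite time from nonnegative $C_c^\infty$ data, provided the dimension and the exponent are large. The singularity is modelled on a positive, discretely self-similar solution. This gives a negative answer to the supercritical global regularity problem for these equations. It also shows that the higher-order Keller–Osserman estimates, which hold in the mean, have no pointwise counterpart.

## 1. Introduction

Consider the real scalar equation
$$u_t+(-\Delta)^mu+|u|^{p-1}u=0,\qquad x\in\mathbb R^n,\quad p>1. \tag{1}$$

**Known results.** For $m=1$ the maximum principle gives universal pointwise bounds of Keller–Osserman type [6, 9], such as $|u|\le((p-1)t)^{-1/(p-1)}$. For $m\ge2$ integral versions survive. Kon'kov and Shishkov [7] proved universal bounds in the mean, and stabilization in $L^1_{\rm loc}$, for nonnegative solutions of a large class of evolution inequalities. They assume a generalized Keller–Osserman condition, which here reads $p>1$. This leaves the basic question of whether absorption controls solutions pointwise.

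Equation (1) is the gradient flow of a convex energy, so it has unique global energy solutions. To my knowledge, all large-data boundedness results require $n\le2m$ or $p\le\frac{n+2m}{n-2m}$; see [2, 3, 12]. Above this exponent the known results concern small solutions [2] or weak solutions [3].

Galaktionov [4, §1.3] listed global regularity for (1) as one of three model supercritical open problems; see also the appendix of [5]. The other two are the defocusing Schrödinger and wave equations. Blow-up is now known for both: see Merle–Raphaël–Rodnianski–Szeftel [8] for the first, and Cadiot–Ionescu–Palasek [1] and Shao–Wei–Zhang [10] for the real scalar wave equation. I know of no earlier example of blow-up for (1), for any $m,n,p$.

**Theorem.** *For every integer $m\ge3$ there are $n_0(m)$ and $p_0(m)$ such that the following holds for all $n\ge n_0$ and all real $p\ge p_0$.*

**(A)** *Equation (1) has a smooth radial solution $U$ on $(-\infty,0)\times\mathbb R^n$ such that, for some $\lambda>1$ and $c_1,c_2>0$,*
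$$U(t,x)=\lambda^{\frac1{p-1}}U(\lambda t,\lambda^{\frac1{2m}}x),\qquad c_1\le(|t|+|x|^{2m})^{\frac1{p-1}}\,U(t,x)\le c_2 .$$

**(B)** *There is a radial function $0\le u_0\in C_c^\infty(\mathbb R^n)$ such that the classical solution with $u(-1)=u_0$ exists on $[-1,0)$ and*
$$|t|^{\frac1{p-1}}\|u(t)-U(t)\|_{L^\infty}\to0\qquad(t\uparrow0).$$
*In particular $u(t,0)\to+\infty$.*

The time translates of $U$ show that no pointwise Keller–Osserman bound holds, even for smooth positive solutions. The proof uses no computer assistance. The thresholds $n_0,p_0$ are not computed, and the case $m=2$ remains open.

**Idea of the proof.** In the variable $s=|x|^2/(2n)$, the radial Laplacian tends to $\partial_s$ as $n\to\infty$. The limiting linear equation has the solution $e^te^{-as}\sin bs$, where $a+ib=e^{i\pi/m}$. For $m\ge3$ we have $a>0$, so this wave grows towards the origin. It vanishes at the origin and peaks on a sphere.

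For large $p$ the absorption concentrates on that sphere and grows very fast in time. It therefore emits a wave of the same form, but much shorter and faster. The new wave is amplified on its way inward and peaks on a much smaller sphere. We close this cascade with a fixed point theorem.

Discrete self-similarity was used for defocusing wave equations in [11] and [1], with different mechanisms.

## 2. Notation and the limiting kernel

Fix $m\ge3$. The constants $C,c>0$ depend only on $m$. Radial functions are written as functions of $s=|x|^2/(2n)$. Put
$$\nu=\frac n2,\qquad X=-\Delta=-\partial_s-\frac s\nu\partial_s^2,\qquad A=X^m,\qquad Ig(s)=\int_s^\infty g .$$
For bounded $f$ on $t\le0$ with support in a fixed ball, and $n>2m$, let
$$\mathcal Gf(t)=\int_0^\infty e^{-rA}f(t-r)\,dr .$$
Then $(\partial_t+A)\mathcal Gf=f$, and $\mathcal Gf(t)$ vanishes at spatial infinity.

Let $\theta=\pi/m$, $a=\cos\theta$, $b=\sin\theta$, $s_0=\theta/b\in(1,2)$, and
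$$\phi_\alpha(s)=b^{-1}e^{-a(s-s_0)}\sin(bs-\alpha),\qquad \phi=\phi_0 .$$
Then $\phi(0)=0$, $\phi(s_0)=1$, $\phi''(s_0)=-1$, and $|\phi|<1$ on $[0,\infty)\setminus\{s_0\}$.

For a power series $F=\sum_kF_k\tau^k$ put $|F|_r=\sum_k|F_k|r^k$. This quantity is submultiplicative. When the coefficients depend on $s$, define
$$TF=\sum_{l\ge0}(-\partial_\tau)^lI^{m(l+1)}F=\int_s^\infty R(\partial_\tau,s'-s)F(s')\,ds',$$
where
$$R(\sigma,\xi)=\sum_{l\ge0}\frac{(-\sigma)^l\xi^{ml+m-1}}{(ml+m-1)!}.$$
Thus $T$ inverts the limiting operator $\partial_\tau+(-\partial_s)^m$.

**Lemma 1.** *There is $\delta_1\in(0,a)$ such that, for $\xi>0$, $r\ge0$ and $j=0,1,2$,*
$$\Big|\partial_\xi^j\Big(R(1,\xi)+\frac2me^{a\xi}\cos(b\xi+\theta)\Big)\Big|\le Ce^{(a-c)\xi}, \tag{2}$$
$$\big|\partial_\xi^jR(\partial_\tau,\xi)(e^\tau F)\big|_r\le Ce^{r+a\xi}|F|_{r+\delta_1\xi}. \tag{3}$$

*Proof.* Let $z_1,\dots,z_m$ be the roots of $Q(z)=z^m+1$. The Laplace transform of $R(\sigma,\cdot)$ is $(z^m+\sigma)^{-1}$. Hence $R(1,\xi)=-\frac1m\sum_lz_le^{z_l\xi}$, which gives (2).

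We claim that, for some $\delta_0<a$,
$$y\le\delta_0|Q(z)|\qquad\text{whenever }\operatorname{Re}z=a+y,\ y>0. \tag{4}$$
For $m=3$ we have $|Q|=|z+1|\,|(z-\frac12)^2+\frac34|\ge\frac32\sqrt3\,y$, and $\frac2{3\sqrt3}<\frac12$.

For $m\ge4$ write $z=z_l|z|e^{i\eta}$ with $|\eta|\le\pi/m$. Then
$$|Q|^2=(|z|^m-1)^2+4|z|^m\sin^2\frac{m\eta}2\ge\Big(\frac{2m}\pi\Big)^2|z|^{m-1}|z-z_l|^2 .$$
So (4) holds with $\delta_0=\frac\pi{2m}a^{-(m-1)/2}$. This is less than $a$ because $a^{(m+1)/2}>\frac25>\frac\pi8$. Indeed, $a^{(m+1)/2}=2^{-5/4}$ for $m=4$, and $a^{(m+1)/2}\ge1-\frac{m+1}4\theta^2$ for $m\ge5$.

Let $R_k(\xi)=\partial_\sigma^kR(1,\xi)$. For $k\ge1$,
$$R_k^{(j)}(\xi)=\frac{(-1)^kk!}{2\pi i}\int_{\operatorname{Re}z=a+y}\frac{z^je^{z\xi}}{Q(z)^{k+1}}\,dz .$$
Partial fractions give $|z^j/Q|\le\frac1m\sum_l|z-z_l|^{-1}$. Hence the integral of $|z|^j|Q|^{-2}$ over the line is at most $\pi/y$. Use (4) for the other $k-1$ factors of $Q$, and take $y=k/\xi$. For any fixed $\delta_1\in(\delta_0,a)$, Stirling's formula gives
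$$|R_k^{(j)}(\xi)|\le Ce^{a\xi}(\delta_1\xi)^k .$$
This also holds for $k=0$. Finally,
$$R(\partial_\tau,\xi)(e^\tau F)=e^\tau\sum_k\frac{R_k(\xi)}{k!}\partial_\tau^kF,\qquad \sum_k\frac{y^k}{k!}|\partial_\tau^kF|_r=|F|_{r+y}.$$
The rearrangement is legitimate because $R$ is entire in $\sigma$ of order $1/m<1$. This proves (3). ∎

**Parameters and norms.** Fix $\delta\in(\delta_1,a)$. Let $L$ be large, with
$$bL+\theta\in\tfrac\pi2+2\pi\mathbb Z. \tag{5}$$
We first choose $L$ in terms of $m$. We then take any $p\ge L^{3m}$ and any $n\ge n_0(m,L)$. Constants $C_L$ depend only on $m$ and $L$. Put
$$\epsilon=\delta L^{1-m},\qquad \rho(s)=\epsilon s^m,\qquad w(t)=(1+|t|)^{-1}.$$
For a series with coefficients depending on $s$, define
$$[F]_j=\sum_{k\ge j}|F_k(s)|\rho(s)^k,\qquad [F]=[F]_0,$$
$$\|F\|=\max\Big\{\sup_{s\ge0}(1+s)^{2m}[F],\ \ \sup_{0<s\le2}\frac{[F]_2}{\epsilon^2s},\ \ \max_{j,k\le2}\,\sup_{s\le2}|\partial_s^jF_k|\Big\}.$$

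Let $N$ be the largest integer with $m(N+2)\le\nu/2-1$, and let $\pi_N$ denote truncation at degree $N$. For a function $f(t,s)$ on $t\le0$, set
$$J_tf=\sum_{k\le N}\partial_t^kf(t,\cdot)\frac{\tau^k}{k!},\qquad [f]_j=[J_tf]_j,\qquad \|f\|_*=\sup_{t\le0}\frac{\|J_tf\|}{w(t)} .$$
Derivatives are weak derivatives, and inequalities involving them hold almost everywhere.

The map $J_t$ respects products and analytic functions modulo $\tau^{N+1}$. Hence $[fg]\le[f][g]$ and $[e^g]\le e^{g+[g]_1}$. The quantities $[f]_j$ also commute with the scalings $(t,s)\mapsto(\ell^mt,\ell s)$.

## 3. The limit of large dimension

In this section $o_n(1)$ denotes a quantity that depends only on $m,L,n$ and tends to zero as $n\to\infty$.

**Lemma 2.** *Let $F(t)$, $t\le0$, be power series with coefficients supported in $2\le s\le3L$ and with $[F(t)]\le w(t)$. Then*
$$\|TF(t)\|\le e^{CL}w(t).$$
*If moreover $\pi_NF(t)=J_tf$, then*
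$$\|J_t\mathcal Gf-TF(t)\|\le o_n(1)\,w(t).$$

*Proof.* **Step 1: the Newton potential.** On radial functions,
$$X^{-1}g(s)=\frac\nu{\nu-1}\Big(Ig(s)+s\int_0^1y^{\nu-1}g(ys)\,dy\Big). \tag{6}$$
Let $s_1\in(0,1)$ be a constant depending only on $m$, to be chosen in Step 2. Put $\omega(s)=\max\{s,(s+s_1)/2\}$ and $\|g\|_{(i)}=\sup\omega^i|g|$.

The function $\omega$ is convex, $\omega'\ge\frac12$, and $s\omega'\le\omega$. Hence $X\omega^{-i}\ge\frac i4\omega^{-i-1}$ for $1\le i\le\nu/2-1$. For these $i$ the maximum principle gives
$$\|X^{-1}g\|_{(i)}\le\frac4i\|g\|_{(i+1)} . \tag{7}$$
The same bound holds for $I$ and all $i\ge1$. Since $\omega(ys)\ge y\omega(s)$ for $y\le1$, formula (6) also gives, for each fixed $i$,
$$\|(X^{-1}-I)g\|_{(i)}\le C_i\,\nu^{-1}\|g\|_{(i+1)} . \tag{8}$$

**Step 2: the top weight.** Let $\gamma=m(N+2)$, so that $\nu/2-1-m<\gamma\le\nu/2-1$. Suppose $g$ is supported in $[2,3L]$ and $\|g\|_{(\gamma)}\le1$. We claim that
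$$\int_0^\infty\|e^{-rA}g\|_{(\gamma)}\,dr\le o_n(1). \tag{9}$$

*The region $s\ge s_1$.* Normalize the radial $L^2$ norm by the measure $s^{\nu-1}ds$. Then $\|g\|_{L^2}\le C_L$. By (6),
$$X^{-1}s^{-i-1}=\frac{\nu}{i(\nu-1-i)}s^{-i}\qquad(0<i<\nu-1).$$
Since $|g|\le C_Ls^{-\nu/2-2m\pm1}$ for both signs, we get $|A^{-2}g|\le C_Ln^{-2m}s^{-\nu/2\pm1}$. Thus $\|A^{-2}g\|_{L^2}\le C_Ln^{-2m}$, and the spectral theorem gives
$$\|Xe^{-rA}g\|_{L^2}\le C_L\,r^{-1/m}(1+n^mr)^{-2}.$$
The integral of the right side over $r>0$ is $C_Ln^{1-m}$. Cauchy–Schwarz in (6) gives $|v(s)|\le s^{1-\nu/2}\|Xv\|_{L^2}$ for $v=e^{-rA}g$. Therefore $\omega^\gamma|v|\le s_1^{-m}\|Xv\|_{L^2}$ on $s\ge s_1$, and this region contributes $o_n(1)$.

*The region $s\le s_1$.* The heat kernel at a complex time $\eta$ has $L^1$ norm $(\cos\arg\eta)^{-n/2}$. Integrating $e^{\eta z}e^{-\eta X}$ along the rays $\arg\eta=\pm(\frac\pi2-\frac\pi{8m})$ gives
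$$\|(X-z)^{-1}\|_{L^\infty\to L^\infty}\le C^n/|z|\qquad\text{for }|\arg z|\ge\tfrac\pi{4m}.$$
Apply Cauchy's formula on the boundary of $\{|\arg z|<\frac\pi{4m}\}\cup\{|z|<1\}$, and rescale. This shows that $e^{-rA}$ and $(rA)^2e^{-rA}$ have norm at most $C_0^n$ on $L^\infty$, with $C_0=C_0(m)$.

By (7), $g$ and $A^{-2}g$ are bounded by $C_L$. So on $s\le s_1$,
$$\omega^\gamma|e^{-rA}g|\le C_L\,s_1^\gamma C_0^n(1+r)^{-2}.$$
Choose $s_1$ with $C_0s_1^{1/4}<1$. Since $\gamma=n/4+O(1)$, this proves (9).

**Step 3: downward recursion.** Let $V_k$ and $W_k$ be the coefficients of $J_t\mathcal Gf$ and of $TF$. Thus $V_k=\mathcal GF_k$ for $k\le N$, and $V_k=0$ for $k>N$. A polyharmonic function that vanishes at infinity is zero, so
$$V_k=X^{-m}\big(F_k-(k+1)V_{k+1}\big)\qquad(k<N). \tag{10}$$
The series defining $W_k$ is the infinite iterate of
$$W_k=I^m\big(F_k-(k+1)W_{k+1}\big). \tag{11}$$

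Put $\langle g\rangle_k=\epsilon^k\sup_t\|g(t)\|_{(m(k+2))}/w(t)$. By (7), for $k<N$,
$$\langle X^{-m}F_k\rangle_k\le\frac{CL^{3m}}{(k+1)^m},\qquad \langle(k+1)X^{-m}g\rangle_k\le\Big(\frac{CL}{k+1}\Big)^{m-1}\langle g\rangle_{k+1}.$$
The same bounds hold for $I^m$ and all $k$. A product of $l$ consecutive factors $(CL/(k+1))^{m-1}$ is at most $((CL)^l/l!)^{m-1}\le e^{C'L}2^{-l}$. Also $\langle V_N\rangle_N\le o_n(1)$, by (9) and $w(t-r)\le w(t)$. Consequently
$$\langle W_k\rangle_k\le\frac{e^{CL}}{(k+1)^m},\qquad \langle V_k\rangle_k\le\frac{e^{CL}}{(k+1)^m}+2^{k-N}o_n(1)\quad(k\le N).$$

Fix $k$ and $l$, and iterate (10) and (11) $l$ times. For large $n$ both remainders have $\langle\cdot\rangle_k$ at most $e^{CL}2^{-l}$. By (8), the difference of the two finite sums tends to zero as $n\to\infty$. Since $l$ is arbitrary, $\langle V_k-W_k\rangle_k\to0$, uniformly in $F$. The bounds above control the tails in $k$, so
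$$\sum_k\langle W_k\rangle_k\le e^{CL},\qquad \sum_k\langle V_k-W_k\rangle_k\le o_n(1).$$
Since $|g|\rho^k\le\langle g\rangle_k\,w\,(s/\omega)^{mk}\omega^{-2m}$, this controls the first two entries of $\|\cdot\|$.

**Step 4: derivatives in $s$.** Let $k\le2$ and $j\le3\le m$. Apply $X^j$ to (10) and $(-\partial_s)^j$ to (11). By (7), (8) and Step 3, both results are bounded by $e^{CL}w$, and they differ by at most $o_n(1)w$. For radial $g$,
$$g'(s)=-\int_0^1\nu y^{\nu-1}(Xg)(ys)\,dy .$$
Use this identity for $g$, $Xg$ and $X^2g$. For $s\le2$ it gives
$$|g'+Xg|+|g''-X^2g|\le C\nu^{-1}\big(\|X^2g\|_\infty+\|X^3g\|_\infty\big).$$
Taking $g=V_k$ controls the last entry of $\|\cdot\|$. ∎

## 4. One step of the cascade

From now on $o(1)$ refers to $L\to\infty$, uniformly in all other parameters.

### 4.1. The ansatz

Choose continuous cutoffs $\chi,\chi_1$ with values in $[0,1]$. Let $\chi=1$ on $[0,L/4]$ and $\chi=0$ on $[L/2,\infty)$. Let $\chi_1=1$ on $[0,2]$ and $\chi_1=0$ on $[3,\infty)$. Put
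$$P_\alpha=e^t\phi_\alpha(s)\chi(s),\qquad \zeta=(1-t)e^t\chi_1(s).$$
Since $\rho(s)\le\delta s$ for $s\le L$, and $\delta<a$, we have
$$\|P_\alpha\|_*+\|\zeta\|_*\le C,\qquad \|P_\alpha-P_0\|_*\le C|\alpha|. \tag{12}$$

Let $\mathcal K$ be the set of pairs $(E,\ell)$, with $E$ real and continuous on $(-\infty,0]\times[0,\infty)$, such that
$$E(0,0)=0,\qquad \|E\|_*\le L^{-1/4},\qquad |\ell s_0/L-1|\le L^{-1/8}.$$
Given such a pair, put $\lambda=\ell^m$ and $\Lambda=\lambda^{1/(p-1)}$. Then $1<\Lambda=1+o(1)$.

For a number $\beta\in[0,L^{1-m}]$, chosen below, set
$$V=P_0+E+\beta\zeta,\qquad Y(t,s)=\sum_{i\ge0}\Lambda^{-i}\big(V(\lambda^{-i}t,\ell^{-i}s)-\beta\big)\quad(s\le2).$$
We have $V(0,0)=\beta$ and $\|V\|_*\le C$. So, for $s\le2$,
$$[V-\beta]\le C(|t|+s),\qquad [Y]_1\le C\epsilon,\qquad [Y]_2\le C\epsilon^2 . \tag{13}$$

Consider the rectangle $-\lambda^{1/2}\le t\le0$, $0\le s\le2$. There $Y-e^t\phi$ and its derivatives of order at most two are $O(L^{-1/4})$, since the terms with $i\ge1$ contribute $O(1/L)$. Thus $Y_t\ge\frac12$ and $-2\le Y_{ss}\le-\frac12$ in a fixed neighbourhood of $(0,s_0)$, and $Y\le1-c$ on the rest of the rectangle.

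It follows that $Y(0,\cdot)$ has a unique maximum point $s_*=s_0+O(L^{-1/4})$. Put $Y_*=Y(0,s_*)=1+o(1)$. On the rectangle,
$$Y(t,s)\le Y_*-c\min\{1,\ |t|+(s-s_*)^2\}. \tag{14}$$

By the choice of $\zeta$, neither $Y(0,\cdot)$ nor $Y_t(0,\cdot)$ depends on $\beta$. We may therefore define
$$d=\frac\lambda{Y_t(0,s_*)},\qquad M=\frac pd,\qquad \beta=(1-\Lambda^{-1})(M-Y_*). \tag{15}$$
Then $cL^m\le d\le CL^m$, $M\ge cL^{2m}$, and $0<\beta\le CL^{-m}\log L\le L^{1-m}$.

The candidate solution is
$$u=\sum_{i\in\mathbb Z}\Lambda^{-i}V^{(i)},\qquad V^{(i)}(t,s)=V(\lambda^{-i-1}t,\ell^{-i-1}s).$$
Since $|V|\le Cw(t)(1+s)^{-2m}$ and $1<\Lambda<\lambda$, the series converges locally uniformly away from $(0,0)$. It satisfies
$$u(t,s)=\Lambda u(\lambda t,\ell s). \tag{16}$$
On the strip $S=\{t\le0,\ 2\le s<2\ell\}$, definition (15) gives $u=M+Z+h$, where
$$Z=Y(t/\lambda,s/\ell)-Y_*,\qquad h=\sum_{j\ge0}\Lambda^{j+1}V(\lambda^jt,\ell^js).$$
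The bounds on $V$ give, on $S$,
$$[h]\le e^{\rho(s)}|\phi(s)|\chi(s)+o(1),\qquad\text{and}\qquad [h]\le CL^{-2m}\ \text{ if }s\ge L/2. \tag{17}$$

### 4.2. The absorption concentrates on a sphere

Let $S_0$ be the part of $S$ where $|t|<\lambda^{3/2}$. For $j\ge1$, let $S_j$ be the part where $\lambda^{j+1/2}\le|t|<\lambda^{j+3/2}$. Put
$$\bar s=\ell s_*=(1+o(1))L,\qquad \mathcal B=\{-L^2\le t\le0,\ |s-\bar s|\le\sqrt L\}\subset S_0 .$$

**Lemma 3.** *On $S_j$ we have $M/2\le\Lambda^ju\le2M$. The function $f=\mathbf 1_S\,(u/M)^p$ satisfies*
$$[f]\le e^{-cL^2}w(t)\qquad\text{outside }\mathcal B. \tag{18}$$
*On $\mathcal B$ there is a polynomial $q$ in $\tau$, with coefficients depending on $(t,s)$, such that*
$$J_tf=\pi_N\big(f(0,s)e^{t+\tau+q}\big),\qquad [q]\le C\big(|s-\bar s|+(1+|t|)L^{-1/2}\big). \tag{19}$$
*Moreover, for $|s-\bar s|\le\sqrt L$,*
$$ce^{-CL^{m-2}(s-\bar s)^2}\le f(0,s)\le Ce^{-cL^{m-2}(s-\bar s)^2}. \tag{20}$$

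*Proof.* Suppose $[g]\le C$. Since $p/M^2\le CL^{-m}$, the series for the logarithm gives
$$\big[p\log(1+g/M)-dg\big]\le CL^{-m},\qquad \big[(1+g/M)^p\big]\le Ce^{d(g+[g]_1)}. \tag{21}$$

*The sets $S_j$ with $j\ge1$.* Put $g=\Lambda^ju-M$. By (15),
$$g+Y_*=\sum_{i\ge j}\Lambda^{j-i}(V^{(i)}-\beta)+\sum_{i<j}\Lambda^{j-i}V^{(i)} .$$
The terms are estimated as follows.

- For $i>j$, (13) gives $[V^{(i)}-\beta]\le C(\lambda^{j-i+1/2}+\ell^{-i})$.
- For $i=j$, the spatial argument is at most $2/\ell$. Since $\phi(0)=0$, we get $[V^{(j)}-\beta]=o(1)$.
- For $i<j$, the time weight gives $[V^{(i)}]\le C\lambda^{i-j+1/2}$.

Hence $[g+1]=o(1)$, which proves the bound on $u$. By (21), $[f]\le C\Lambda^{-jp}e^{-d/2}$. Since $\Lambda^{-jp}\le\lambda^{-j}\le2\lambda^{3/2}w(t)$, (18) follows on these sets.

*The set $S_0\setminus\mathcal B$.* On $S_0$ we have $[Z+h]\le C$, which gives the bound on $u$. By (13), $d[Z]_1\le CL$, so
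$$[f]\le C\exp\big(CL+d(Z+[h])\big).$$
Since $w(t)\ge\frac12\lambda^{-3/2}$ here, it suffices to show that $d(Z+[h])\le-cL^2$ outside $\mathcal B$.

For $s\ge L/2$ this follows from (14), (17) and $m\ge3$. For $2\le s\le L/2$ we have
$$Z+[h]\le|\phi(s/\ell)|+e^{\rho(s)}|\phi(s)|-1+o(1)\le-c .$$
Indeed, for $s\le\sqrt L$ the first term is $o(1)$, $\rho(s)=o(1)$, and $\sup_{s\ge2}|\phi|<1$. For $\sqrt L\le s\le L/2$ the second term is $o(1)$, and $s/\ell\le s_0/2+o(1)$.

*The set $\mathcal B$.* By (17) and (21), $[\log f-dZ]\le CL^{-m}$. The bounds on $Y_{ss}$ then give (20). By the choice of $d$,
$$d\,\partial_tZ-1=O\big(|t|L^{-m}+|s-\bar s|/L\big)=O(L^{-1/2}).$$
Put $q=J_t\log f-\log f(0,s)-t-\tau$. Up to $O(L^{-m})$, the contributions to $[q]$ are as follows.

- The constant term is $O(|t|L^{-1/2})$.
- The linear term contributes $O(|t|L^{1-m}+|s-\bar s|)$, because $\rho(s)\le CL$.
- The remaining terms contribute $d[Z]_2\le Cd\epsilon^2\le CL^{2-m}$.

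This proves (19). ∎

### 4.3. The emitted wave has the original shape

Put
$$\mu=\int_{|s-\bar s|\le\sqrt L}f(0,s)\,ds,\qquad K=\frac{2b}m\,\mu\,e^{a(\bar s-s_0)},\qquad \alpha=b(\bar s-L).$$
By (20), $\mu\ge cL^{1-m/2}$. Hence $K\ge1$.

**Proposition 4.** *If $L$ is large, $p\ge L^{3m}$ and $n\ge n_0(m,L)$, then*
$$D:=-K^{-1}\mathcal Gf-P_\alpha\qquad\text{satisfies}\qquad\|D\|_*\le CL^{-1/2}.$$

*Proof.* Let $F=F^{\rm in}+F^{\rm out}$, where
$$F^{\rm in}=\mathbf 1_{\mathcal B}\,f(0,s)e^{t+\tau+q},\qquad F^{\rm out}=(1-\mathbf 1_{\mathcal B})J_tf .$$
Then $\pi_NF=J_tf$ and $[F]\le C_Lw$. Lemma 2 and (18) give
$$\|J_t\mathcal Gf-TF^{\rm in}\|\le\big(o_n(1)+e^{CL-cL^2}\big)w(t).$$
Truncation does not increase $\|\cdot\|$, and $K\ge1$. So it remains to prove that
$$H:=K^{-1}TF^{\rm in}+e^{t+\tau}\phi_\alpha\chi\qquad\text{satisfies}\qquad\|H\|\le CL^{-1/2}w(t).$$
For $t<-L^2$ this is clear, because $F^{\rm in}=0$.

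Let $t\ge-L^2$. Put $\hat\rho(s)=1$ for $s\le2$, and $\hat\rho(s)=\rho(s)$ for $s>2$. It suffices to show
$$|\partial_s^jH|_{\hat\rho(s)}\le CL^{-1/2}e^{t/2-cs} \tag{22}$$
for $j=0$ and all $s$, and for $j=1,2$ and $s\le2$. (For the second entry of $\|\cdot\|$, note that $[H]_2\le\rho^2|H|_1$ when $s\le2$.) Since $H$ vanishes for $s>\bar s+\sqrt L$, we may assume $s\le\bar s+\sqrt L$.

Let $\mathsf P$ be the probability measure $\mu^{-1}f(0,s')\,ds'$ on $|s'-\bar s|\le\sqrt L$. By (20) and $m\ge3$, for each fixed $C$,
$$\int\big(|s'-\bar s|+L^{-1/2}\big)e^{C|s'-\bar s|}\,d\mathsf P(s')\le C'L^{-1/2}. \tag{23}$$
On the support of $\mathsf P$ we have $\epsilon s'^{\,m-1}=\delta+o(1)$. Also $s'^{\,m}-s^m\ge s'^{\,m-1}(s'-s)$ for $s\le s'$. Since $\delta_1<\delta<a$, it follows that for $s\le s'$,
$$\hat\rho(s)+\delta_1(s'-s)\le\rho(s'),\qquad \hat\rho(s)-as\le C-cs . \tag{24}$$

Write $e^q=1+(e^q-1)$ in $F^{\rm in}$. By (3) and (24), the second summand contributes to the left side of (22) at most
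$$Ce^{\hat\rho(s)-as}\int e^{a(s'-\bar s)}\,e^t\,[q]\,e^{[q]}\,d\mathsf P(s').$$
By (19), (23) and (24), this is at most $CL^{-1/2}e^{t/2-cs}$.

The rest of $H$ equals $e^{t+\tau}\psi(s)$, where
$$\psi(s)=\frac\mu K\int_{s'>s}R(1,s'-s)\,d\mathsf P(s')+\phi_\alpha(s)\chi(s).$$
Condition (5) gives the exact identity
$$\frac\mu K\cdot\frac2m\,e^{a(\bar s-s)}\cos\big(b(\bar s-s)+\theta\big)=\phi_\alpha(s).$$
For $s\le L/4$, (2) and (23) therefore give $|\psi^{(j)}(s)|\le CL^{-1/2}e^{-as}$ for $j\le2$. For $s\ge L/4$ we have $|\psi|\le Ce^{-as}$, and there $e^{-cs}\le CL^{-1/2}e^{-cs/2}$. In both cases (24) yields (22). ∎

## 5. Proof of (A)

Recall that $\phi_\alpha(0)=-b^{-1}e^{as_0}\sin\alpha$. Given $(E,\ell)\in\mathcal K$, let $\alpha'\in(-\frac\pi2,\frac\pi2)$ be the solution of
$$\phi_{\alpha'}(0)+D(0,0)=\beta .$$
By Proposition 4 it exists, and $|\alpha'|\le CL^{-1/2}$. Define
$$E'=P_{\alpha'}-P_0+D-\beta\zeta,\qquad \ell'=\frac{L+\alpha'/b}{s_*}.$$
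Then $E'(0,0)=0$. By (12) and Proposition 4, $\|E'\|_*\le CL^{-1/2}$. Also $|\ell's_0/L-1|\le CL^{-1/4}$. So $(E,\ell)\mapsto(E',\ell')$ maps $\mathcal K$ into itself when $L$ is large. Fix such an $L=L(m)$, and let $p_0=L^{3m}$ and $n_0=n_0(m,L)$.

Give $\mathcal K$ the topology of locally uniform convergence. We check the hypotheses of the Schauder–Tychonoff theorem.

*The set.* $\mathcal K$ is nonempty and convex. It is closed, because the bound on $\|E\|_*$ consists of pointwise convex constraints on finitely many weak derivatives.

*Compactness.* The functions $f$ and $\partial_tf$ are uniformly bounded and supported in a fixed ball. Hence $\mathcal Gf$, $\partial_t\mathcal Gf$ and $\nabla_x\mathcal Gf$ are uniformly bounded. By Arzelà–Ascoli the image of the map is relatively compact.

*Continuity.* The function $Y$, taken with $\beta=0$, depends continuously on $(E,\ell)$. So does $Y_t$, because the second derivatives of $Y$ are uniformly bounded. So does $s_*$, because the maximum point is unique. Hence $d,M,\beta,u,K,\alpha$ depend continuously on $(E,\ell)$. Along a convergent sequence in $\mathcal K$, the functions $f$ converge boundedly almost everywhere. So $\mathcal Gf$ converges pointwise, and by equicontinuity locally uniformly.

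The map therefore has a fixed point. There $\ell'=\ell$ gives $\alpha'=\alpha$, and then $E'=E$ gives
$$V=P_\alpha+D=-K^{-1}\mathcal Gf,\qquad\text{so}\qquad(\partial_t+A)V=-K^{-1}f .$$
Now use $\Lambda\lambda=\Lambda^p$, identity (16), and the fact that the intervals $\ell^{-j}[2,2\ell)$ partition $(0,\infty)$. In distributions on $t<0$,
$$(\partial_t+A)u=-\frac\Lambda K\sum_{j\in\mathbb Z}\Lambda^{jp}f(\lambda^jt,\ell^js)=-\kappa u^p,\qquad \kappa=\frac\Lambda{KM^p}>0 .$$
Hence $U=\kappa^{1/(p-1)}u$ solves (1), and (16) is the stated self-similarity.

By Lemma 3, $(|t|+s^m)^{1/(p-1)}u$ lies between two positive constants on $S$. This quantity is invariant under the scaling (16). The same bounds therefore hold for all $s>0$, and by continuity at $s=0$. Since $U$ is continuous and positive, interior parabolic regularity shows that it is smooth. ∎

## 6. Proof of (B)

We localize $U$ by the classical Lyapunov–Perron method. Let $\mathcal X$ be the space of radial continuous functions vanishing at infinity, with the supremum norm. The semigroup $e^{-tA}$ is uniformly bounded on $\mathcal X$. Equation (1) is locally well posed in $\mathcal X$, and its solutions are classical after the initial time. They depend on the data in a $C^2$ way, since $p>2$.

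For $g$ near $U_0=U(-1)$, let $v$ be the solution with $v(-1)=g$, and put
$$\mathcal R(g)(x)=\Lambda^{-1}v(-\lambda^{-1},\lambda^{-1/(2m)}x).$$
Self-similarity gives $\mathcal R(U_0)=U_0$. By Duhamel's formula the derivative of $\mathcal R$ at $U_0$ has the form $\mathcal L=\mathcal L_0+\mathcal C$, where
$$\mathcal L_0^kg=\Lambda^{-k}\big(e^{-(1-\lambda^{-k})A}g\big)(\lambda^{-k/(2m)}\,\cdot\,).$$
Thus $\mathcal L_0$ has spectral radius at most $\Lambda^{-1}<1$.

The operator $\mathcal C$ is the Duhamel term with potential $pU^{p-1}=O((1+|x|)^{-2m})$. It maps the unit ball to a bounded, uniformly Lipschitz, uniformly decaying family, so it is compact. Hence the spectrum of $\mathcal L$ in $|z|>\Lambda^{-1}$ consists of isolated eigenvalues of finite multiplicity.

Choose $r\in(\Lambda^{-1},1)$ such that there is no spectrum on $|z|=r$. Let $\Pi$ be the spectral projection for $|z|>r$, which is real and has finite rank. By density there is a finite-dimensional space $\mathcal Y$ of radial $C_c^\infty$ functions that $\Pi$ maps isomorphically onto its range.

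Let $\Sigma$ be the Banach space of sequences $(g_k)_{k\ge0}$ in $\mathcal X$ with $\sup_kr^{-k}\|g_k\|_\infty<\infty$. Near zero define the $C^1$ map $\Psi:\Sigma\times\mathcal Y\to\Sigma\times\mathcal X$ by
$$\Psi(g,\varphi)=\Big(\big(U_0+g_{k+1}-\mathcal R(U_0+g_k)\big)_{k\ge0},\ \ g_0-\varphi\Big).$$
Its derivative at zero is invertible. Indeed, the system $g_{k+1}-\mathcal Lg_k=h_k$, $g_0-\varphi=\eta$ is solved uniquely in three steps.

1. The growth condition forces $\Pi g_k=-\sum_{i\ge k}\mathcal L^{k-i-1}\Pi h_i$.
2. The equation $\Pi\varphi=\Pi g_0-\Pi\eta$ determines $\varphi$.
3. The components $(1-\Pi)g_k$ follow by forward recursion from $(1-\Pi)(\eta+\varphi)$.

By the inverse function theorem, $\Psi(g,\varphi)=(0,\eta)$ is solvable for all small $\eta$, and $\varphi\to0$ as $\eta\to0$.

Take $\eta=(\chi_R-1)U_0$, where $0\le\chi_R\le1$ is a radial $C_c^\infty$ function equal to one on $|x|\le R$. Then $\eta\to0$ as $R\to\infty$, and
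$$u_0:=U_0+g_0=\chi_RU_0+\varphi\in C_c^\infty .$$
The elements of $\mathcal Y$ are supported in one fixed ball, on which $U_0$ has a positive lower bound. So $u_0\ge0$ for large $R$.

By construction, $\mathcal R^k(u_0)=U_0+g_k\to U_0$. Let $u$ now denote the solution with $u(-1)=u_0$. By scaling and induction on $k$, it exists on $[-1,0)$. By continuous dependence,
$$\Lambda^{-k}u(\lambda^{-k}t,\lambda^{-k/(2m)}x)\to U(t,x)$$
uniformly on $[-1,-\lambda^{-1}]\times\mathbb R^n$. Together with the self-similarity of $U$, this is the convergence stated in (B). ∎
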